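\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}
\begin{document}

\title[Gibbs dynamics for the periodic KP-I equation]{Global dynamics and invariance of the Gibbs measure for the periodic KP-I equation}
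\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every rectangular torus, the KP-I equation
\[
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u+3\partial_x(u^2)=0
\]
has a global flow which is defined almost everywhere with respect to the low-temperature Gibbs measure and preserves that measure. The flow is the limit of the Galerkin approximations. Every random weak solution whose law is dominated by a multiple of the Gibbs measure coincides with it. The data lie almost surely outside the scaling-critical space $H^{-1/2,0}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The subject of this paper is the periodic KP-I initial-value problem
\begin{equation}\label{kp}
\begin{cases}
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u+3\partial_x(u^2)=0;\\
u(0)=\phi,
\end{cases}
\end{equation}
with data in thermal equilibrium. The spatial domain is $\T=(\R/2\pi\Z)\times(\R/2\pi\gamma^{-1}\Z)$, $\gamma>0$, and $u$ is real with mean zero in $x$. Any rectangular torus, and any other normalization of the coefficients, reduces to this case by rescaling.

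KP-I is a quasilinear problem \cite{MST}. On $\R^2$, Ionescu, Kenig and Tataru \cite{IKT} proved global well-posedness in the energy space, using $X^{s,b}$ norms on frequency-dependent time intervals. Local well-posedness on $\R^2$ has since been extended to $H^{s,0}$, $s>1/2$; see \cite{GPW}, \cite{Guo}, \cite{KSS}. On the square torus, after the work in \cite{IK} and \cite{Zh}, Bozgan and Radu \cite{BR} recently reached the energy space. The scaling-critical space is $H^{-1/2,0}$.

The conserved energy also defines, formally, an invariant Gibbs measure. The rigorous study of such measures goes back to Lebowitz, Rose and Speer \cite{LRS} and Bourgain \cite{Bo1}, \cite{Bo2}. Invariance is known, among other cases, for KdV \cite{Bo1}, the Benjamin--Ono equation \cite{De}, defocusing Schr\"odinger equations in two dimensions \cite{Bo2}, \cite{DNY}, and the cubic wave equation in three dimensions \cite{BDNY}. We know of no such result in the literature for KP-I. Here the measure lives below the scaling-critical space, more than $3/2$ derivatives below the energy space. We prove that it nevertheless carries a unique global flow.

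We write $\int$ for the average over $\T$ and $\la f,g\ra=\int fg$. Frequencies $k=(\xi,\eta)\in\Z\times\gamma\Z$ are measured by $|k|=\max(|\xi|,|\eta|^{1/2})$. For dyadic $N\geq1$ let $P_N$ be the Fourier projection to $|k|\leq N$, and let $u_N=P_Nu$. Let $\cP_N$ be the space of real functions $u=P_Nu$ with mean zero in $x$. Elements of $\bigcup_N\cP_N$ are called \emph{test functions}. Set
\[
c(k)=\frac{\xi^2}{\xi^4+3\eta^2}\quad(\xi\neq0),\qquad c(0,\eta)=0,\qquad H(u)=\frac12\sum_{\xi\ne0}\frac{\wh u(k)\wh u(-k)}{c(k)}-\int u^3.
\]
Then \eqref{kp} reads $\partial_tu=\cK(u)$, where $\cK(u)=\partial_x\nabla H(u)$.

Fix an inverse temperature $\beta>0$. Let $\mu$ be the law of the real random distribution whose coefficients $\wh u(k)$, $\xi>0$, are independent centered complex Gaussians with $\EE|\wh u(k)|^2=c(k)/\beta$, and $\wh u(0,\eta)=0$. Since $H$ is unbounded below, the Gibbs weight must be tamed by the mass, as in \cite{LRS}. The mass is infinite $\mu$-almost surely, so we use its Wick-ordered version. Define
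\[
M_N(u)=\int u_N^2-\EE_\mu\int u_N^2,\qquad
\cZ_N(\beta,\alpha)=\EE_\mu\exp\Big(\beta\int u_N^3-\alpha M_N(u)^4\Big).
\]
The truncated Gibbs measure is the probability measure
\begin{equation}\label{rhoN}
d\rho_N=\mathrm{const}\cdot e^{-\beta H(u)-M_N(u)^4}\,du\quad\text{on }\cP_N.
\end{equation}
It is preserved by the global flow $S^N_t$ of the Galerkin system $\partial_tu=P_N\cK(u)$ on $\cP_N$.

The variance of $\int u_N^3$ grows like $\log N$, as in the $\Phi^3_3$ model of Oh, Okamoto and Tolomeo \cite{OOT}. The natural requirement on $\cZ_N$ is therefore polynomial growth, and we set
\[
\beta_c=\inf\{\beta>0:\ \text{for every }\alpha>0,\ \cZ_N(\beta,\alpha)\text{ grows at most polynomially in }N\}.
\]

Let $H^{s,0}$ be the space of real distributions with mean zero in $x$ and $\sum|\xi|^{2s}|\wh u(k)|^2<\infty$. Let $\bH=\bigcap_{s<-1/2}H^{s,0}$. For a test function $e$ we define, whenever the limits exist,
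\begin{equation}\label{limits}
\cK_e(u)=\lim_{N\to\infty}\la\cK(u_N),e\ra,\qquad M(u)=\lim_{N\to\infty}M_N(u).
\end{equation}
A \emph{weak solution} on an interval $I$ is a path $u(t)$ with continuous Fourier coefficients such that
\begin{equation}\label{weak}
\la u(t_2)-u(t_1),e\ra=\int_{t_1}^{t_2}\cK_e(u(t))\,dt
\end{equation}
for all test functions $e$ and all $t_1,t_2\in I$. No counterterm appears in the equation.

\begin{theorem}\label{main}
One has $\beta_c<\infty$, and the following hold for every $\beta>\beta_c$.

(a) The measures $\rho_N$ converge weakly on $\bH$ to a probability measure $\rho$, and $\rho(H^{-1/2,0})=0$. The limits \eqref{limits} exist $\rho$-almost everywhere.

(b) There is a measurable map $\phi\mapsto(S_t\phi)_{t\in\R}\in C(\R:\bH)$ such that $S_t\phi$ is a weak solution of \eqref{kp} for $\rho$-almost every $\phi$. For all $t,t'\in\R$,
\[
(S_t)_*\rho=\rho,\qquad S_{t+t'}=S_t\circ S_{t'}\ \ \text{and}\ \ M\circ S_t=M\quad\rho\text{-a.e.}
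\]

(c) Let $u$ be a random weak solution on an interval $I\ni0$, defined on any probability space. Assume that, for some $A<\infty$,
\begin{equation}\label{adm}
\mathrm{Law}(u(t))\leq A\rho\quad\text{for all }t\in I.
\end{equation}
Then almost surely $u(t)=S_t(u(0))$ for all $t\in I$.

(d) For all $t_0>0$ and $s<-1/2$,
\[
\sup_{|t|\leq t_0}\|S_t^NP_N\phi-S_t\phi\|_{H^{s,0}}\to0\quad\text{in $\rho$-probability as }N\to\infty.
\]
\end{theorem}

Because $M$ is conserved, the flow also preserves every measure $F(M)\rho$. This includes the Gibbs measures with a sharp cutoff $|M|\le\mathrm{const}$. Condition \eqref{adm} is the bounded compression condition of the theory of flows of rough vector fields \cite{DL}, \cite{Am}. Uniqueness among all rough weak solutions should not be expected; see \cite{Ra}. We do not compute $\beta_c$, and we make no claim about the solutions of the untruncated equation with data $P_N\phi$.

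The main content of the theorem is part (c). Once the measure is available, stationary weak solutions follow by compactness, as in \cite{AC} and \cite{BTT}. That argument does not show that they are determined by their data. The usual remedy is to expand the solution around a Gaussian object, but a heuristic count shows that there is no gain here. A mode $|k|\approx N$ has size $N^{-1}$. It interacts with $N^3$ pairs of comparable modes, whose resonance function ranges over an interval of length $N^3$. So about one pair is nearly resonant, and it changes the mode by $N\cdot N^{-2}$ in unit time. The problem is thus critical for the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY}. See \cite{BCST} for another problem at this threshold.

We never estimate the difference of two solutions. Instead we use complete integrability, following the idea of commuting flows of Killip and Vi\c{s}an \cite{KV}, which was combined with invariant measures in \cite{KMV}. For large $\kappa$ and very small $\tau$ we build a map $T=T_{\kappa,\tau}$, defined outside a set of very small measure, such that, roughly,
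\begin{equation}\label{scheme}
\begin{cases}
T\text{ preserves }\rho;\\
T\text{ maps solutions satisfying \eqref{adm} to solutions};\\
\la Tu-u,e\ra=\tau\cK_e(u)+o(\tau)\text{ in }L^1(\rho).
\end{cases}
\end{equation}
These properties let the errors of successive steps be added with no stability factor. They force $u(t)=\lim T^{t/\tau}u(0)$.

Up to a translation, $T$ is the Hamiltonian flow of a Bloch eigenvalue of the Lax operator $i\partial_y+\partial_x^2+u$ (see \cite{Dr}, \cite{Kr}), conjugated by $e^{\kappa x}$. If $y$ is regarded as time, the conjugation confines frequency $\xi$ to time intervals of length $(\kappa|\xi|)^{-1}$. This leads to spaces modeled on the short-time $\ell^1$ Besov spaces of \cite{IKT}, in which a Gibbs-distributed potential is a small perturbation.

The first line of \eqref{scheme} follows from an energy estimate: the Galerkin truncation $T^N$ of $T$ changes $H$ by $O(N^{-1/5})$, with overwhelming probability. The second line requires control of a commutator of two rough vector fields, and we obtain it from the same estimate. Since $T^N$ is symplectic, the commutator tested against $e$ is a derivative of the energy increment in the smooth direction $\partial_xe$. The increment is analytic in that direction, and small shifts in that direction hardly change the measure. So the derivative is small because the increment is.

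Section \ref{notation} contains the notation and the function spaces. In section \ref{statements} we state the properties of $\rho$ and the precise form of \eqref{scheme}, and in section \ref{proofmain} we deduce Theorem \ref{main}. The map $T$ is constructed in section \ref{bilinear}, and the energy estimate is proved in section \ref{energy}. Sections \ref{commute} and \ref{consistent} establish \eqref{scheme}. Section \ref{measure}, which uses only section \ref{notation}, contains the construction of $\rho$.

\section{Notation and definitions}\label{notation}

Constants may depend on $\gamma$, $\beta$, the test function, and exponents such as $p$ and $\eps$. They do not depend on $\kappa$, except in sections \ref{energy} and \ref{commute}, where $\kappa$ is fixed. The letters $J,K,L,N$ denote dyadic numbers $\geq1$. Let $\Pi_1=P_1$ and $\Pi_L=P_L-P_{L/2}$ for $L\geq2$. Let $\cF_N$ be the $\sigma$-algebra generated by $u_N$.

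The length $|k|$ is subadditive, a ball of radius $L$ contains $O(L^3)$ frequencies, and $c(k)\leq|k|^{-2}$. Dyadic summation gives
\begin{equation}\label{conv}
\sum_{|k|\leq L}c(k)\lesssim L,\qquad\sum_{|k|>L}c(k)^2\lesssim L^{-1},\qquad\sum_lc(l)c(k-l)\lesssim(1+|k|)^{-1}.
\end{equation}
We use standard facts about Gaussian measures, for which see \cite{NP}. These include the Poincar\'e inequality and hypercontractivity: a polynomial $F$ of degree $d$ in Gaussian variables satisfies
\begin{equation}\label{hyper}
\|F\|_{L^p}\lesssim p^{d/2}\|F\|_{L^2},\qquad p\geq2.
\end{equation}
Together with Bernstein's inequality this gives, for all $p<\infty$ and $\eps>0$,
\begin{equation}\label{supnorm}
\big\|\,\|u_L\|_{L^\infty}\big\|_{L^p(\mu)}\lesssim L^{1/2+\eps}.
\end{equation}
We write $O(N^{-\infty})$ for a quantity which is $O(N^{-p})$ for every $p$. A family of events indexed by $N$ is \emph{negligible} if their measures are $O(N^{-\infty})$.

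For $\delta\in(0,1)$ and $u$ with mean zero in $x$ define
\[
\|u\|_{\bW^\delta}=\sup_LL^{-\delta}\Big(L^{-1/2}\|\Pi_Lu\|_{L^\infty}+\sup_{\xi\neq0}c(k)^{-1/2}|\wh{\Pi_Lu}(k)|\Big).
\]
Since $\sum_\eta c(k)|k|^{2\delta}\lesssim|\xi|^{2\delta}$, closed balls of real elements of $\bW^\delta$ are compact in $H^{s,0}$ when $s+\delta<-1/2$. For $\kappa\geq1$ let
\[
B_\kappa=\{u\text{ real}:\ \|u\|_{\bW^{1/100}}\leq\kappa^{1/100}\}.
\]
Note that $P_NB_\kappa\subset B_\kappa$.

The operator $\omega(D)=-i\partial_y-\partial_x^2-2\kappa\partial_x$ has symbol
\[
\omega(k)=\eta+\xi^2-2i\kappa\xi.
\]
One has $1+|\omega(k)|\gtrsim1+|k|$, and $|\omega(k)|\gtrsim1$ for $k\neq0$. Let $G$ be the multiplier with symbol $G(k)=1/\omega(k)$ for $k\neq0$ and $G(0)=0$. Let $Q_J$ be the Fourier projection to
\[
\Sigma_J=\{k:\ J\leq1+|\omega(k)|<2J\},
\]
and let $\Delta_K$ be the projection to $K\leq|\xi|<2K$. Eigenfunctions are measured in the norms
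\[
\|\psi\|_{X^+}=\sum_JJ^{11/20}\|Q_J\psi\|_{L^2},\qquad\|\psi\|_{X^-}=\sum_JJ^{-9/20}\|Q_J\psi\|_{L^2}.
\]
The operator $G:X^-\to X^+$ is bounded uniformly in $\kappa$. Potentials and their increments are measured in the norms
\[
\|u\|_{\bZ}=\sup_{\|\psi\|_{X^+}\leq1}\big(\|u\psi\|_{X^-}+\|\overline u\psi\|_{X^-}\big),\qquad\|v\|_{\bV}=\sum_KK^{-9/20}\|\Delta_Kv\|_{L^2}.
\]
The spaces $\bZ$ and $\bV$ are the completions of the complex trigonometric polynomials with mean zero in $x$. Taking $\psi=1$ shows that $\bZ\subset X^-$. The projections $P_N$ are contractions on $\bV$ and converge strongly to the identity.

\section{The main estimates}\label{statements}

We begin with the measure. Let $f_N$ be the density of $\rho_N$ with respect to the law of $u_N$ under $\mu$.

\begin{proposition}\label{propmeasure}
(a) $\beta_c<\infty$.

(b) Assume $\beta>\beta_c$. There are $q>1$ and a probability measure $\rho$ on the space of Fourier series with the following property. If $\nu=\rho$, or $\nu=\rho_{N'}$ with $N'\geq N$, then the law of $u_N$ under $\nu$ has a density $g$ with respect to its law under $\mu$. Uniformly in $\nu$,
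\begin{equation}\label{density}
\|g\|_{L^q(\mu)}\lesssim N^C,\qquad|g-f_N|\leq CN^{-1/4}f_N+r,\qquad\|r\|_{L^1(\mu)}=O(N^{-\infty}).
\end{equation}
\end{proposition}

The proof is in section \ref{measure}. From now until that section $\beta>\beta_c$, and $\nu$ is as in the proposition. We record some consequences.

The total variation distance between $(P_N)_*\rho$ and $\rho_N$ tends to zero. In particular $\rho$ is translation invariant. Events in $\cF_N$ that are negligible for $\mu$ are negligible for $\rho_N$, and those that are negligible for $\rho_N$ are negligible for $\rho$.

If $F$ is $\cF_N$-measurable, H\"older's inequality gives $\|F\|_{L^p(\nu)}\lesssim N^{C/p}\|F\|_{L^{pq'}(\mu)}$. Since $p$ may be increased at will,
\begin{equation}\label{transfer}
\|F\|_{L^p(\mu)}\lesssim_pa\ \text{ for all }p\quad\Longrightarrow\quad\|F\|_{L^p(\nu)}\lesssim_{p,\eps}N^\eps a\ \text{ for all }p,\eps.
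\end{equation}
For a polynomial of bounded degree one may take $a=\|F\|_{L^2(\mu)}$. Hence, by \eqref{conv}, if $k\neq0$ and $|b(l,l')|\leq1$ then
\begin{equation}\label{quad}
\Big\|\sum_{\substack{l+l'=k\\N/2<\max(|l|,|l'|)\leq N}}b(l,l')\wh u(l)\wh u(l')\Big\|_{L^p(\nu)}\lesssim|k|^{1/2}N^{-1/3}.
\end{equation}
In the same way $\|M_N-M_{N/2}\|_{L^p(\nu)}\lesssim N^{-1/3}$. So the limits \eqref{limits} exist $\rho$-a.e.\ and in $L^p(\rho)$, and
\begin{equation}\label{tail}
\|\cK_e(u)-\cK_e(u_N)\|_{L^p(\nu)}\lesssim_eN^{-1/3}.
\end{equation}
Also $\|\cK_e\|_{L^p(\nu)}\lesssim N^C\|e\|_{L^2}$ for $e\in\cP_N$, with a constant independent of $e$.

An \emph{$A$-admissible solution} is a random weak solution on a compact interval $I$ which satisfies \eqref{adm}. We allow the underlying measure space to have total mass at most $1$. Thus the restriction of an $A$-admissible solution to an event is again $A$-admissible.

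\begin{lemma}\label{paths}
Let $\delta\in(0,1)$ and let $p$ be sufficiently large. Every $A$-admissible solution satisfies
\[
\EE\sup_{t\in I}\|u(t)\|_{\bW^\delta}^p\lesssim_{p,\delta}A(1+|I|).
\]
The same bound holds with $A=1$, uniformly in $N$, for $S^N_t\phi$ when $\phi$ has law $\rho_N$.
\end{lemma}

\begin{proof}
Let $\ell(t)$ be either $L^{-1/2}\Pi_Lu(t)$ evaluated at a point of $\T$, or $c(k)^{-1/2}\wh{\Pi_Lu}(t,k)$. By \eqref{transfer}, $\EE|\ell(t)|^r\lesssim_rAL$ for every $r\geq1$. By the equation, $\EE|\ell'(t)|^2\lesssim AL^C$. For $t_1\in I$,
\[
\sup_I|\ell|^p\leq|\ell(t_1)|^p+p\int_I|\ell|^{p-1}|\ell'|\,dt.
\]
Thus $\EE\sup_I|\ell|^p\lesssim_pA(1+|I|)L^C$, with an exponent $C$ independent of $p$. Now sum over $k$, use $\|\Pi_Lu\|_{L^\infty}^p\lesssim_pL^3\int|\Pi_Lu|^p$, multiply by $L^{-\delta p}$, and sum over $L$.
\end{proof}

For large $\kappa$ and $|\tau|\leq\kappa^{-9}$ we define in section \ref{bilinear} a measurable map $T=T_{\kappa,\tau}$ on $B_\kappa$, with values in the real distributions with mean zero in $x$. It has the following three properties.

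\begin{proposition}\label{propinv}
$T_*(\mathbf 1_{B_\kappa}\rho)\leq\rho$.
\end{proposition}

\begin{proposition}\label{propcomm}
If $u$ is an $A$-admissible solution with $u(t)\in B_\kappa$ for all $t\in I$, then $t\mapsto Tu(t)$ is an $A$-admissible solution.
\end{proposition}

\begin{proposition}\label{propcons}
For every test function $e$,
\[
\lim_{\kappa\to\infty}\ \sup_{0<|\tau|\leq\kappa^{-9}}\int_{B_\kappa}\big|\tau^{-1}\la Tu-u,e\ra-\cK_e(u)\big|\,d\rho(u)=0.
\]
\end{proposition}

\section{Proof of the main theorem}\label{proofmain}

\emph{The measure.} By \eqref{transfer} and Bernstein's inequality, $\|u\|_{\bW^\delta}$ has bounded moments under $\rho$ and $\rho_N$, for every $\delta$. So these measures are tight on $\bH$. Their finite-dimensional marginals converge, and therefore $\rho_N\to\rho$ weakly. The sum of $|\xi|^{-1}|\wh u(k)|^2$ over $L/2<|\xi|\leq L$, $|\eta|\leq L^2$ has $\mu$-mean $\approx1$ and $\mu$-variance $O(L^{-3})$. By \eqref{transfer} and the Borel--Cantelli lemma, $\rho$-almost surely this sum is $\gtrsim1$ for all large $L$. Hence $\rho(H^{-1/2,0})=0$, and part (a) follows.

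\emph{Uniqueness.} We show that two admissible solutions on the same probability space, with the same value at time $0$, agree almost surely. Let $u$ be $A$-admissible on $[0,t]$; negative times are treated in the same way. Put $n=\lceil t\kappa^9\rceil$, $\tau=t/n$, and $T=T_{\kappa,\tau}$. Starting from $u^0=u$ on the whole space $\Omega_0$, define
\[
\Omega_{j+1}=\Omega_j\cap\{u^j(t')\in B_\kappa\text{ for all }t'\in[0,t]\},\qquad u^{j+1}=Tu^j\ \text{ on }\Omega_{j+1}.
\]
By Proposition \ref{propcomm} every $u^j$ is $A$-admissible on $\Omega_j$. By Lemma \ref{paths}, $\Omega_j\setminus\Omega_{j+1}$ has probability $O(\kappa^{-10})$, uniformly in $j$. So the probability of $\Omega_n$ tends to $1$ as $\kappa\to\infty$. This step is Bourgain's invariant measure argument \cite{Bo1}.

Let $t_j=(n-j-1)\tau$ and $v^j=u^j(t_j)$. On $\Omega_n$ we have the telescoping identity
\[
u(t)-T^nu(0)=\sum_{j=0}^{n-1}\big[u^j(t_j+\tau)-Tv^j\big].
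\]
The pairing of the $j$th term with a test function $e$ is
\begin{equation}\label{onestep}
\int_{t_j}^{t_j+\tau}\big[\cK_e(u^j(t'))-\cK_e(v^j)\big]\,dt'-\big[\la Tv^j-v^j,e\ra-\tau\cK_e(v^j)\big].
\end{equation}
By Proposition \ref{propcons}, the second bracket is $o(\tau)$ in $L^1(\Omega_n)$, uniformly in $j$. In the integral, replace $\cK_e$ by the polynomial $\cK_e\circ P_L$ and use \eqref{tail}. The time derivative of this polynomial along $u^j$ is $O(L^C)$ in $L^1$. So the integral is $O(\tau L^{-1/3}+\tau^2L^C)$ in $L^1$. Sum over $j$, let $\kappa\to\infty$, and then let $L\to\infty$. We obtain
\[
\la T^nu(0),e\ra\to\la u(t),e\ra\quad\text{in probability}.
\]
The left side depends only on $u(0)$. This proves the claim.

\emph{Existence.} Let $\phi$ have law $\rho$ and put $U_N(t)=S^N_tP_N\phi$. The law of $U_N$ differs by $o(1)$ in total variation from the law of the stationary Galerkin solution with marginals $\rho_N$. The stationary laws are tight on $C(\R:\bH)$, by Lemma \ref{paths} and the uniform $L^2$ bound on the time derivative of each Fourier coefficient. Hence the laws of $U_N$ are tight, and every limit point has marginals $\rho$. By \eqref{tail},
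\[
\limsup_{N\to\infty}\EE\min\Big(1,\Big|\la U_N(t_2)-U_N(t_1),e\ra-\int_{t_1}^{t_2}\cK_e(P_LU_N(t))\,dt\Big|\Big)\lesssim L^{-1/3}.
\]
This bound passes to every limit point. Letting $L\to\infty$ and using \eqref{tail} again, we see that every limit point is the law of a weak solution. The same argument, applied to $M_L$ and the conserved quantity $M_N$, shows that this solution conserves $M$.

We conclude with the argument of Gy\"ongy and Krylov \cite{GK}. Any limit in law of pairs $(U_N,U_{N'})$, $N,N'\to\infty$, is a pair of admissible solutions with equal data. By uniqueness it is concentrated on the diagonal. So $U_N$ is Cauchy in probability in $C(\R:\bH)$. We define $S_t\phi$ to be its limit. This proves (d), and all of (b) except the group law.

If $u$ is as in (c), then $S_t(u(0))$ is an admissible solution with the same data, so (c) follows from uniqueness. Applying (c) to $t\mapsto S_{t+t'}\phi$ gives the group law. \qed

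\section{Bilinear estimates and the Bloch eigenvalue}\label{bilinear}

\begin{lemma}\label{bilin}
Uniformly in $\kappa\geq1$,
\begin{align}
\|v\|_{\bZ}&\lesssim\|v\|_{\bV},\label{b1}\\
\|\partial_x(\psi\overline\varphi)\|_{\bV}&\lesssim\|\psi\|_{X^+}\|\varphi\|_{X^+},\label{b2}\\
\|\Pi_Lu\|_{\bZ}&\lesssim(\kappa L)^{-1/20}\|u\|_{\bW^{1/100}}.\label{b3}
\end{align}
\end{lemma}

\begin{proof}
On $\Sigma_J$ one has $|\xi|\leq J$ and $|\eta+\xi^2|\leq2J$, so $\#\Sigma_J\lesssim J^2$. Fix $k=(\xi,\eta)$ with $|\xi|\approx K$, and count the $l=(\xi',\eta')\in\Sigma_J$ with $k+l\in\Sigma_{J'}$. There are none unless $K\lesssim\max(J,J')$. Subtracting the two constraints gives
\[
|\eta+\xi^2+2\xi\xi'|\lesssim\max(J,J').
\]
So $\xi'$ takes $O(\max(J,J')/K)$ values, and for each of them $\eta'$ takes $O(\min(J,J'))$ values. By the Cauchy--Schwarz inequality,
\begin{equation}\label{tri}
\Big|\int\Delta_Kv\cdot Q_J\psi\cdot\overline{Q_{J'}\varphi}\Big|\lesssim\min\Big(\frac{JJ'}{K},J^2\Big)^{1/2}\|\Delta_Kv\|_{L^2}\|Q_J\psi\|_{L^2}\|Q_{J'}\varphi\|_{L^2}.
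\end{equation}
With $a=J'/(KJ)$ we have
\[
(J')^{-9/20}\min(JJ'/K,J^2)^{1/2}=K^{-9/20}J^{11/20}\min(a^{1/20},a^{-9/20}).
\]
The last factor is summable in $J'$, which gives \eqref{b1}. The bound \eqref{b2} follows from \eqref{tri} by duality, since
\[
\sum_{K\lesssim\max(J,J')}K^{11/20}(JJ'/K)^{1/2}\lesssim(JJ')^{11/20}.
\]

For \eqref{b3}, assume $\|u\|_{\bW^{1/100}}=1$. We bound the operator $Q_{J'}(\Pi_Lu)Q_J$ on $L^2$ both by $\|\Pi_Lu\|_{L^\infty}$ and by its Hilbert--Schmidt norm. Its norm is therefore at most
\[
CL^{1/100}\min(L^{1/2},JJ'/L)\leq CL^{1/100-1/10}(JJ')^{2/5}.
\]
If $J,J'\leq\kappa$ then $\xi=0$ on $\Sigma_J\cup\Sigma_{J'}$, and the operator vanishes because $u$ has mean zero in $x$. It remains to note that $\sum_{J'}(J')^{-1/20}J^{-3/20}\mathbf 1_{\max(J,J')>\kappa}\lesssim\kappa^{-1/20}$.
\end{proof}

In particular,
\begin{equation}\label{ball}
\|u\|_{\bZ}\lesssim\kappa^{-1/25}\quad\text{and}\quad\|u-u_N\|_{\bZ}\lesssim N^{-1/20}\qquad\text{for }u\in B_\kappa.
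\end{equation}

Let $\eps_0>0$ be small, independent of $\kappa$, and let $\|u\|_{\bZ}<4\eps_0$. By the contraction principle, the system
\begin{equation}\label{fixed}
\psi=1+G(u\psi-\lambda\psi),\qquad\lambda=\int u\psi
\end{equation}
has a unique solution near $1$ in $X^+$. It is holomorphic in $u$, and $\|\psi-1\|_{X^+}+|\lambda|\lesssim\|u\|_{\bZ}$. Since $\int\psi=1$, it satisfies
\[
(\omega(D)-u+\lambda)\psi=0.
\]
Let $\varphi$ be the solution of the same system with the symbol $G(k)$ and the potential $u$ replaced by their complex conjugates. It is an eigenfunction of the adjoint of $\omega(D)-u$. As $\int\psi\overline\varphi$ is close to $1$, the two eigenvalues are conjugate. Differentiating the equation for $\psi$ and pairing with $\overline\varphi$ gives
\begin{equation}\label{grad}
\nabla\lambda(u)=\frac{\psi\overline\varphi}{\int\psi\overline\varphi}.
\end{equation}
Define
\[
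\cE(u)=\tfrac12\big(\lambda(u)+\overline{\lambda(\overline u)}\big),\qquad Y(u)=\partial_x\nabla\cE(u).
\]
Then $\cE$ is holomorphic and translation invariant, and $\cE(u)=\re\lambda(u)$ for real $u$. By \eqref{b2}, $Y$ is a bounded holomorphic map from $\{\|u\|_{\bZ}<4\eps_0\}$ to $\bV$. By Cauchy's estimates it is Lipschitz on $\{\|u\|_{\bZ}<3\eps_0\}$.

\begin{lemma}\label{lax}
If $u\in\cP_N$ and $\|u\|_{\bZ}<4\eps_0$, then $dH(u)[Y(u)]=0$.
\end{lemma}

\begin{proof}
We use the Lax pair \cite{Dr}
\[
\mathcal L=i\partial_y+\partial_x^2+u,\qquad\mathcal B=-4\partial_x^3-6u\partial_x-3u_x+3i(\partial_x^{-1}u_y),
\]
for which $[\mathcal B,\mathcal L]$ is multiplication by $\cK(u)$. This identity persists after conjugation by $e^{\kappa x}$, which keeps the coefficients periodic and turns $\mathcal L$ into $\kappa^2-\omega(D)+u$. The functions $\psi$ and $\varphi$ are smooth, because $G$ gains one power of $|k|$ in \eqref{fixed}. Applying the identity to $\psi$ and pairing with $\overline\varphi$ gives $\int\cK(u)\psi\overline\varphi=0$. Thus $dH(u)[Y(u)]=-d\cE(u)[\cK(u)]=0$.
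\end{proof}

Let $\Phi_\sigma$ be the flow of $\partial_\sigma u=Y(u)$. Let $\Phi^N_\sigma$ be the flow of $\partial_\sigma u=P_NY(u)$ on the complexification of $\cP_N$. By \eqref{b1} and Picard iteration, there is $\sigma_0\in(0,1]$, independent of $\kappa$ and $N$, with the following property. For $\|u\|_{\bZ}<2\eps_0$ and real $|\sigma|\leq\sigma_0$, both flows exist and stay in $\{\|u\|_{\bZ}<3\eps_0\}$. The increments $\Phi_\sigma u-u$ and $\Phi_\sigma^Nu-u$ are holomorphic in $u$ with values in $\bV$, and have norm $O(|\sigma|)$. By Gronwall's inequality and \eqref{ball}, for large $\kappa$,
\begin{equation}\label{galconv}
\Phi^N_\sigma u_N\to\Phi_\sigma u\quad\text{in }\bZ\text{ as }N\to\infty,\qquad u\in B_\kappa.
\end{equation}
Both flows preserve reality. On $\cP_N$ the flow $\Phi^N_\sigma$ is Hamiltonian for the Poisson operator $\partial_x$. It therefore preserves Lebesgue measure. It also preserves $M_N$, because $\cE$ is translation invariant.

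For large $\kappa$, $|\tau|\leq\kappa^{-9}$ and $u\in B_\kappa$, we now define
\begin{equation}\label{defT}
(T_{\kappa,\tau}u)(x,y)=(\Phi_\sigma u)(x+4\kappa^2\tau,y),\qquad\sigma=-8\kappa^4\tau.
\end{equation}

\section{Energy estimates}\label{energy}

In this section and the next, $\kappa$ is fixed and $N\to\infty$. We estimate the variation of $H$ under $\Phi^N_\sigma$, starting with its rate of change.

\begin{lemma}\label{defect}
The sets
\[
\cN_N=\{u\in\cP_N:\ \|u\|_{\bZ}<3\eps_0,\ |dH(u)[P_NY(u)]|>N^{-1/5}\}
\]
are negligible for $(P_N)_*\mu$, and hence for $\rho_N$.
\end{lemma}

\begin{proof}
Let $u$ have law $(P_N)_*\mu$. We write $a\prec b$ if, for every $\eps>0$, the event $\{\|u\|_{\bZ}<3\eps_0,\ a>N^\eps b\}$ is negligible. By a union bound, the Gaussian bounds below hold simultaneously for polynomially many indices.

Put $R=\partial_x(1-P_N)(u^2)$, which has frequencies $N<|k|\leq2N$. The linear part of $\nabla H(u)$ lies in $\cP_N$. So Lemma \ref{lax} and \eqref{grad} give
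\[
dH(u)[P_NY(u)]=3\la u^2,(1-P_N)Y(u)\ra=-3\re\frac{\int R\psi\overline\varphi}{\int\psi\overline\varphi}.
\]
It suffices to prove that
\begin{equation}\label{goal}
\Big|\int R\psi\overline\varphi\Big|\prec N^{-1/4}.
\end{equation}
By \eqref{conv}--\eqref{supnorm},
\begin{equation}\label{typical}
\|P_Lu\|_{L^\infty}\prec L^{1/2},\qquad|\wh u(k)|\prec|k|^{-1},\qquad|\wh R(k)|\prec N^{1/2}.
\end{equation}
We have $|G(k)|\lesssim(1+|\xi|+|\eta+\xi^2|)^{-1}$. Summing first in $\eta$ gives, uniformly in $l$,
\begin{equation}\label{Gsum}
\sum_{|k|\leq L}|G(k)|^2\lesssim\log(2L),\qquad\sum_{|k-l|\leq L}|G(k)|\lesssim L\log(2L).
\end{equation}
In the second sum each value of $\xi$ contributes $O(\log(2L))$. Since also $|G(k)|\lesssim|k|^{-1}$,
\begin{equation}\label{Gc}
\sum_{\substack{|k|>N/2\\|k-l|\leq N}}|G(k)|c(k-l)\lesssim\sum_{L\leq N}L^{-2}\min\Big(L\log(2L),\frac{L^3}{N}\Big)\lesssim N^{-1/2}\log N.
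\end{equation}

\emph{Step 1: a bound in the Wiener algebra.} Let $a(m)=\sum_{|k|\leq m}|\wh\psi(k)|$. We claim that
\begin{equation}\label{recursion}
a(m)\prec1+a(m^{10/11})\qquad\text{for }1\leq m\leq N^9.
\end{equation}
Choose $L$ with $L\leq m^{10/11}<2L$, and write \eqref{fixed} as
\[
\psi=1+G(uP_L\psi)+G\big(u(1-P_L)\psi-\lambda\psi\big).
\]
A dyadic decomposition in $k-l$, with \eqref{typical} and \eqref{Gsum}, gives $\sup_l\sum_k|G(k)||\wh u(k-l)|\prec1$. So the second term contributes $\prec a(L)$. For the third term, note that $\|\Pi_{L'}\psi\|_{L^2}\lesssim(L')^{-11/20}$, because $\psi$ is bounded in $X^+$. The part of $u(1-P_L)\psi$ with frequencies $|k|\leq m$ therefore has $L^2$ norm
\[
\prec\sum_{L'>L}(m+L')^{1/2}(L')^{-11/20}\lesssim1.
\]
By the Cauchy--Schwarz inequality and the first bound in \eqref{Gsum}, the third term contributes $\prec1$. This proves \eqref{recursion}.

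Now iterate \eqref{recursion} $j$ times and use the trivial bound $a(m)\lesssim m^{3/2}$. This gives $a(N^9)\prec N^{14(10/11)^j}$. Since $j$ is arbitrary, and the same argument applies to $\varphi$,
\begin{equation}\label{wiener}
\sum_{|k|\leq N^9}\big(|\wh\psi(k)|+|\wh\varphi(k)|\big)\prec1.
\end{equation}

\emph{Step 2: a cubic kernel.} For $|l|,|k'|\leq N^9$ define
\[
\mathcal M(l,k')=\sum_{N/2<|k|\leq N^8}\wh R(k'-k)G(k)\wh u(k-l).
\]
We claim that
\begin{equation}\label{kernel}
|\mathcal M(l,k')|\prec N^{-1/4}.
\end{equation}
This random variable has components in the third and first Wiener chaoses only. Since $\EE|\wh R(k)|^2\lesssim N$, the variance of the third component is at most
\[
CN\sum_{|k|>N/2,\ |k-l|\leq N}|G(k)|^2c(k-l)\lesssim N^{-1/2}\log N,
\]
by \eqref{Gc}. By \eqref{hyper}, this component satisfies \eqref{kernel}.

The first component comes from pairing $\wh u(k-l)$ with one of the two factors in $R$. Its modulus is at most
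\begin{equation}\label{contraction}
CN|\wh u(k'-l)|\sum_{|k|>N/2,\ |k-l|\leq N<|k-k'|}|G(k)|c(k-l).
\end{equation}
Let $d=|k'-l|$; we may assume $d\geq1$. If $d>N/2$, then \eqref{contraction} is $\prec N^{-1/2}$ by \eqref{typical} and \eqref{Gc}. If $d\leq N/2$, then $c(k-l)\lesssim N^{-2}$ in the sum. Moreover $k-l=(\xi,\eta)$ lies in a boundary layer:
\[
N-d<|\xi|\leq N\qquad\text{or}\qquad N^2-d^2<|\eta|\leq N^2.
\]
The first layer involves $O(d)$ values of $\xi$. The second has $O(Nd^2)$ points, at which $|G(k)|\lesssim N^{-1}$. With \eqref{Gsum} we get $\sum|G(k)|\lesssim\min(N,d^2)\log N$. So \eqref{contraction} is $\prec(Nd)^{-1}\min(N,d^2)\leq N^{-1/2}$. This proves \eqref{kernel}.

\emph{Step 3: conclusion.} We split the sum
\[
\int R\psi\overline\varphi=\sum_{k,k'}\wh R(k'-k)\wh\psi(k)\overline{\wh\varphi(k')}
\]
according to the size of $k$. The part $|k|>N^8$ is bounded by
\[
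\|R\|_{L^\infty}\|(1-P_{N^8})\psi\|_{L^2}\|\varphi\|_{L^2}\prec N^{7/2}N^{-4}.
\]
In the part $N/2<|k|\leq N^8$ we substitute
\[
\wh\psi(k)=G(k)\sum_l\wh u(k-l)\wh\psi(l)-\lambda G(k)\wh\psi(k).
\]
The term containing $\lambda$ is $\prec N^{1/2}N^{-1}$, by \eqref{typical} and \eqref{wiener}. The other term equals $\sum_{l,k'}\mathcal M(l,k')\wh\psi(l)\overline{\wh\varphi(k')}$, and is $\prec N^{-1/4}$ by \eqref{wiener} and \eqref{kernel}.

In the part $|k|\leq N/2$ one has $N/2<|k'|\leq3N$. The complex conjugate of this part has the form just treated, with $(\psi,\varphi)$ replaced by $(\varphi,P_{N/2}\psi)$ and $G(k)$ by its conjugate. This proves \eqref{goal}.
\end{proof}

Since $\Phi^N_\sigma$ is injective and preserves $M_N$ and Lebesgue measure, \eqref{rhoN} shows that
\begin{equation}\label{liouville}
\rho_N\big\{u:\ \|u\|_{\bZ}<2\eps_0,\ \Phi^N_\sigma u\in\mathcal S,\ |H(\Phi^N_\sigma u)-H(u)|\leq a\big\}\leq e^{\beta a}\rho_N(\mathcal S)
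\end{equation}
for every Borel set $\mathcal S\subset\cP_N$ and every $|\sigma|\leq\sigma_0$.

\begin{lemma}\label{increment}
The sets
\[
\cA_N=\Big\{u\in\cP_N:\ \|u\|_{\bZ}<2\eps_0,\ \sup_{|\sigma|\leq\sigma_0}|H(\Phi^N_\sigma u)-H(u)|>2N^{-1/5}\Big\}
\]
are negligible for $\rho_N$.
\end{lemma}

\begin{proof}
Since $\bZ\subset X^-$, we have the crude bound $|dH(u)[P_NY(u)]|\lesssim N^C$ whenever $\|u\|_{\bZ}<3\eps_0$. Follow the trajectory of $u\in\cA_N$, forward or backward, until $H$ has first changed by $2N^{-1/5}$. The time spent outside $\cN_N$ accounts for at most half of this change. So the time spent in $\cN_N$ is $\gtrsim N^{-C-1}$. By Fubini's theorem and \eqref{liouville}, $\rho_N(\cA_N)\lesssim N^{C+1}\rho_N(\cN_N)$.
\end{proof}

\section{Invariance and commutation}\label{commute}

Translations preserve $\rho$ and map weak solutions to weak solutions. So it suffices to prove Propositions \ref{propinv} and \ref{propcomm} with $\Phi_\sigma$ in place of $T$, where $|\sigma|\leq8\kappa^{-5}$. For $u\in B_\kappa$ we write
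\[
\widetilde u=\Phi^N_\sigma u_N.
\]
If $\kappa$ is large, then $\|u_N\|_{\bZ}<\eps_0$ and $\|\widetilde u\|_{\bZ}<\eps_0$.

\begin{proof}[Proof of Proposition \ref{propinv}]
Let $F\geq0$ be a bounded continuous function of finitely many Fourier coefficients. By \eqref{galconv}, the inclusion $P_NB_\kappa\subset B_\kappa$, and \eqref{density},
\[
\int_{B_\kappa}F(\Phi_\sigma u)\,d\rho=\lim_{N\to\infty}\int_{B_\kappa}F(\widetilde u)\,d\rho\leq\liminf_{N\to\infty}\int_{B_\kappa}F(\Phi^N_\sigma u)\,d\rho_N.
\]
By Lemma \ref{increment} and \eqref{liouville}, the last integral is at most $(1+o(1))\int F\,d\rho_N+o(1)$. This tends to $\int F\,d\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcomm}]
The bound on the laws follows from Proposition \ref{propinv}. By \eqref{ball} the paths of $u$ are continuous in $\bZ$, and hence so are those of $\Phi_\sigma u$. It remains to verify \eqref{weak}.

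Fix a test function $e$, put $h=\partial_xe$, and take $N$ so large that $e\in\cP_N$. For $u\in B_\kappa$ let
\[
z=z(u_N)=d\Phi^N_{-\sigma}(\widetilde u)[h]\in\cP_N.
\]
Cauchy's estimates give $\|z\|_{\bV}\lesssim1$, and therefore
\begin{equation}\label{zbound}
\|z\|_{L^2}\lesssim N^{9/20}.
\end{equation}
Since $\Phi^N_\sigma$ is a Poisson map, $z$ is the Hamiltonian vector field of $u_N\mapsto\la\widetilde u,e\ra$. That is, $\la d\Phi^N_\sigma(u_N)[\partial_xF],e\ra=-\la z,F\ra$ for $F\in\cP_N$. Along the solution, $u_N$ is absolutely continuous and
\[
\partial_tu_N=\partial_xP_N\nabla H(u_N)-3\sum_{L\geq N}\partial_xP_N(u_{2L}^2-u_L^2).
\]
Consequently
\begin{equation}\label{chain}
\frac{d}{dt}\la\widetilde u,e\ra=-dH(u_N)[z]+3\sum_{L\geq N}\la z,u_{2L}^2-u_L^2\ra.
\end{equation}
We show that the right side, as a function of $u$, converges to $\cK_e(\Phi_\sigma u)$ in $L^1(B_\kappa,\rho)$. Integrating \eqref{chain} in time and using \eqref{adm} and \eqref{galconv} then gives \eqref{weak} for $\Phi_\sigma u$. This holds almost surely for fixed $t_1,t_2$, and for all $t_1,t_2$ by continuity.

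\emph{Step 1: the high frequencies.} Set $z=0$ when $u_N\notin B_\kappa$, so that $z$ is $\cF_N$-measurable. Let $L\geq N$ and $v=\Pi_{2L}u$. Under $\mu$, conditionally on $\cF_L$, the variable
\[
\la z,u_{2L}^2-u_L^2\ra=2\la zu_L,v\ra+\la z,v^2\ra
\]
is a Gaussian polynomial of degree two. It is centered because $\int z=0$. By \eqref{conv}, its conditional variance is at most $C\|z\|_{L^2}^2(L^{-2}\|u_L\|_{L^\infty}^2+L^{-1})$. By \eqref{hyper}, \eqref{supnorm}, \eqref{zbound} and \eqref{transfer}, its norm in $L^1(\rho)$ is $O(N^{9/20}L^{-1/2+\eps})$. So the sum in \eqref{chain} tends to zero.

\emph{Step 2: the commutator.} Consider the energy increment along a complex line,
\[
D(\zeta)=H\big(\Phi^N_{-\sigma}(\widetilde u+\zeta h)\big)-H(\widetilde u+\zeta h).
\]
It is holomorphic and $O(N^C)$ on a disc $|\zeta|<\zeta_0$, where $\zeta_0$ is independent of $N$ and $u$, and $\zeta_0\|h\|_{\bZ}\le\eps_0$. Since $\cK_e(\widetilde u)=-dH(\widetilde u)[h]$,
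\begin{equation}\label{key}
-dH(u_N)[z]=\cK_e(\widetilde u)-D'(0).
\end{equation}
Fix a large integer $n$ and let $\zeta_j=jN^{-1/10}$, $1\leq j\leq n$. Differentiating the interpolation polynomial with nodes $0,\zeta_1,\ldots,\zeta_n$ gives
\begin{equation}\label{interp}
|D'(0)|\lesssim_nN^{1/10}\max_{\zeta\in\{0,\zeta_1,\ldots,\zeta_n\}}|D(\zeta)|+N^{C-n/10}.
\end{equation}
At each node, $|D(\zeta)|\leq2N^{-1/5}$ unless $\widetilde u\in\cA_N-\zeta h$.

We check that this exceptional event is negligible. Let $\mathcal U=\beta H+M_N^4$. By \eqref{conv} and \eqref{hyper}, the polynomial $\mathcal U(u+\zeta h)-\mathcal U(u)$ on $\cP_N$ has $L^2(\mu)$ norm $O(N^{-1/10})$ at each node. It is therefore at most $1$ outside a negligible set. Translation invariance of Lebesgue measure and Lemma \ref{increment} give
\[
\rho_N(\cA_N-\zeta h)\lesssim\rho_N(\cA_N)+O(N^{-\infty})=O(N^{-\infty}).
\]
By \eqref{liouville} and Lemma \ref{increment} again, the event $\{u_N\in B_\kappa,\ \widetilde u\in\cA_N-\zeta h\}$ is negligible for $\rho_N$, and hence for $\rho$.

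For $n$ large enough, \eqref{interp} now gives $|D'(0)|\lesssim N^{-1/10}$ outside a negligible set. On that set $|D'(0)|\lesssim N^C$. Thus $D'(0)\to0$ in $L^1(B_\kappa,\rho)$.

\emph{Step 3: the main term.} By \eqref{density}, \eqref{liouville} and Lemma \ref{increment}, the law of $\widetilde u$ under $\mathbf 1_{B_\kappa}\rho$ is at most $C\rho_N$ plus a measure of mass $O(N^{-\infty})$. On the support of this law $|\cK_e(P_L\widetilde u)|\lesssim N^C$ for all $L$. So \eqref{tail} gives
\[
\limsup_{N\to\infty}\int_{B_\kappa}|\cK_e(\widetilde u)-\cK_e(P_L\widetilde u)|\,d\rho\lesssim L^{-1/3}.
\]
By Proposition \ref{propinv} and \eqref{tail}, the same bound holds with $\Phi_\sigma u$ in place of $\widetilde u$. For fixed $L$, $\cK_e(P_L\widetilde u)$ converges boundedly to $\cK_e(P_L\Phi_\sigma u)$, by \eqref{galconv}. Hence $\cK_e(\widetilde u)\to\cK_e(\Phi_\sigma u)$ in $L^1(B_\kappa,\rho)$. In view of \eqref{key}, the proof is complete.
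\end{proof}

\section{Consistency}\label{consistent}

\begin{proof}[Proof of Proposition \ref{propcons}]
Let $h=\partial_xe$. We have $\Phi_\sigma u=u+\sigma Y(u)+O(\sigma^2)$ in $\bV$. Thus \eqref{defT} gives, on $B_\kappa$,
\[
\tau^{-1}\la Tu-u,e\ra=-4\kappa^2\la u,h\ra+8\kappa^4\re d\lambda(u)[h]+O(\kappa^8|\tau|).
\]
On the other hand, $\cK_e(u)=-\la u,c(D)^{-1}h\ra+3\lim_N\la u_N^2,h\ra$. So we must prove that
\begin{equation}\label{expansion}
8\kappa^4\re d\lambda(u)[h]=4\kappa^2\la u,h\ra-\la u,c(D)^{-1}h\ra+3\lim_N\la u_N^2,h\ra+o(1)
\end{equation}
in $L^1(B_\kappa,\rho)$.

Choose $N\approx\kappa^{100}$, and let $\lambda=\sum_n\lambda_n$ be the expansion into homogeneous polynomials. By \eqref{ball} and Cauchy's estimates,
\begin{equation}\label{taylor}
d\lambda(u)[h]=\sum_{n\leq130}d\lambda_n(u_N)[h]+O(\kappa^{-5}),\qquad u\in B_\kappa.
\end{equation}

We compute $\lambda_n$ by the classical Riccati substitution. For a sufficiently small multiple of a trigonometric polynomial, the contraction \eqref{fixed} also works in a high-order Sobolev space. Then $\psi$ is smooth and uniformly close to $1$. With $w=\partial_x\log\psi$, the eigenvalue equation becomes $\omega(D)\log\psi=u+w^2-\lambda$. Therefore
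\[
\lambda=\int w^2,\qquad w=\Gamma(u+w^2),\qquad\Gamma=\partial_xG.
\]
The symbol of $\Gamma$ vanishes for $\xi=0$, and otherwise
\[
\Gamma(k)=-\frac{1}{2\kappa+i(\xi+\eta/\xi)},\qquad|\Gamma(k)|\leq\frac1{2\kappa}.
\]
Comparing homogeneous terms, we find for every trigonometric polynomial $u$
\[
w_1=\Gamma u,\qquad w_n=\sum_{i+j=n}\Gamma(w_iw_j)\quad(n\geq2),\qquad\lambda_n=\sum_{i+j=n}\int w_iw_j.
\]

\emph{The term $n=2$.} We have $d\lambda_2(u)[h]=2\la u,\Gamma(D)\Gamma(-D)h\ra$. The symbol is even, and for fixed $k$
\[
\re\big(\Gamma(k)\Gamma(-k)\big)=\re\frac1{(2\kappa+i\eta/\xi)^2+\xi^2}=\frac1{4\kappa^2}-\frac1{16\kappa^4c(k)}+O(\kappa^{-6}).
\]
This produces the first two terms on the right of \eqref{expansion}.

\emph{The term $n=3$.} Here
\[
\lambda_3(u)=2\sum_{k_1+k_2+k_3=0}\Gamma(k_1)\Gamma(-k_1)\Gamma(k_2)\Gamma(k_3)\,\wh u(k_1)\wh u(k_2)\wh u(k_3).
\]
The multiplier of $8\kappa^4\lambda_3$ is bounded by $1$, and tends to $1$ at every triple with $\xi_1\xi_2\xi_3\neq0$. By \eqref{quad} and dominated convergence, $8\kappa^4d\lambda_3(u_N)[h]$ converges in $L^1(\rho)$ to the third term on the right of \eqref{expansion}.

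\emph{The terms $n\geq4$.} By linearity we may assume that $h$ is a single exponential. Evaluate $w_n$ and $\dot w_n=dw_n[h]$ at $u_N$, and let $\|\cdot\|_p$ denote the norm of $L^p(\mu\times\T)$. Since $c(k)\leq\xi^{-2}$,
\[
\|w_1\|_2^2\lesssim\sum_{0<|\xi|\leq N}\sum_\eta\frac1{(\eta+\xi^2)^2+4\kappa^2\xi^2}\lesssim\frac{\log\kappa}{\kappa}=:a^2.
\]
By translation invariance, the laws of $|w_n|$ and $|\dot w_n|$ at a point of $\T$ do not depend on the point. So by \eqref{hyper}, their norms $\|\cdot\|_4$ and $\|\cdot\|_2$ are comparable. The recursion and the bound on $\Gamma$ now give, by induction,
\[
\|w_n\|_4\lesssim_n\kappa^{1-n}a^n,\qquad\|\dot w_n\|_4\lesssim_n\kappa^{-n}a^{n-1}.
\]
Hence $\|d\lambda_n(u_N)[h]\|_{L^2(\mu)}\lesssim_n(a/\kappa)^{n-1}\lesssim\kappa^{-22/5}$ for $n\geq4$. By \eqref{transfer}, these terms of \eqref{taylor} are $o(\kappa^{-4})$ in $L^1(\rho)$. This proves \eqref{expansion}.
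\end{proof}

\section{Construction of the measure}\label{measure}

\begin{proof}[Proof of Proposition \ref{propmeasure} (a)]
The variational estimate below follows the one for the $\Phi^3_3$ measure in \cite{OOT}. It is simpler here because a loss of $\log N$ is allowed.

Let $U$ have the law of $u_N$ under the measure $\mu$ with $\beta=1$. Put $\mathfrak m(v)=\int v^2-\EE\int U^2$ and $\|v\|_E^2=\sum_{\xi\ne0}|\wh v(k)|^2/c(k)$. Then
\begin{equation}\label{scaling}
\cZ_N(\beta,\alpha)=\EE\,e^{\Psi(U)},\qquad\Psi(v)=\beta^{-1/2}\int v^3-\alpha\beta^{-4}\mathfrak m(v)^4.
\end{equation}
Consider the probability measure with density $e^\Psi/\cZ_N$ relative to the law of $U$. The mean of $\Psi$ under it, minus its relative entropy, equals $\log\cZ_N$. By Talagrand's transportation inequality \cite{Ta}, it is the law of $U+\theta$ for some random $\theta\in\cP_N$ such that $\frac12\EE\|\theta\|_E^2$ is at most the relative entropy. Thus
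\begin{equation}\label{variational}
\log\cZ_N\leq\EE\big[\Psi(U+\theta)-\tfrac12\|\theta\|_E^2\big].
\end{equation}

Below, $\Xi$ denotes nonnegative random variables whose moments are bounded uniformly in $N$. Since $\|\Pi_L\theta\|_{L^2}\lesssim L^{-1}\|\theta\|_E$, Bernstein's inequality gives
\begin{equation}\label{GN}
\|\theta\|_{L^3}\lesssim\sum_LL^{1/2}\|\Pi_L\theta\|_{L^2}\lesssim\|\theta\|_{L^2}^{1/2}\|\theta\|_E^{1/2}.
\end{equation}
In $\int\Pi_LU\cdot\theta^2$, one factor $\theta$ has frequency $\gtrsim L$. Hence by \eqref{supnorm}
\[
\Big|\int U\theta^2\Big|\lesssim\sum_LL^{-1}\|\Pi_LU\|_{L^\infty}\|\theta\|_{L^2}\|\theta\|_E\leq\Xi\,\|\theta\|_{L^2}\|\theta\|_E.
\]
Also $|\int U^2\theta|\leq\|\theta\|_E^2+\sum_{|k|\le N}c(k)|\wh{U^2}(k)|^2$, and by \eqref{conv} the last sum has mean $O(\log(2N))$. Since $\EE\int U^3=0$, Young's inequality yields
\begin{equation}\label{cubic}
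\EE\int(U+\theta)^3\leq C\,\EE\big[\|\theta\|_E^2+\|\theta\|_{L^2}^6\big]+C\log(2N).
\end{equation}

The variable $\|\Pi_LU\|_{L^2}$ has mean $O(L^{1/2})$, and Lipschitz constant $O(L^{-1})$ for the norm $\|\cdot\|_E$. By Gaussian concentration and \eqref{GN},
\[
|\la U,\theta\ra|\leq C\|\theta\|_{L^2}^{1/2}\|\theta\|_E^{1/2}+\Xi\,\|\theta\|_{L^2}.
\]
Insert this into the identity $\|\theta\|_{L^2}^2=\mathfrak m(U+\theta)-\mathfrak m(U)-2\la U,\theta\ra$. We get
\begin{equation}\label{massbound}
\|\theta\|_{L^2}^6\leq C\|\theta\|_E^2+C|\mathfrak m(U+\theta)|^3+\Xi.
\end{equation}
The constants in \eqref{cubic} and \eqref{massbound} depend only on $\gamma$. If $\beta$ is large, the terms $C\beta^{-1/2}\|\theta\|_E^2$ are absorbed in \eqref{variational}. The cube of $\mathfrak m(U+\theta)$ is absorbed by its fourth power, for every $\alpha>0$. So $\log\cZ_N(\beta,\alpha)\lesssim_{\alpha,\beta}\log(2N)$.
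\end{proof}

\begin{proof}[Proof of Proposition \ref{propmeasure} (b)]
All expectations are now taken under $\mu$. Let $F_N=\exp(\beta\int u_N^3-M_N^4)$ and $\cZ_N=\EE F_N$, so that $f_N=F_N/\cZ_N$. Jensen's inequality gives $\cZ_N\gtrsim1$. Choose $\beta'<\beta$ in the set that defines $\beta_c$, and let $q_0=(\beta/\beta')^{1/2}$. By \eqref{scaling},
\begin{equation}\label{crude}
\|F_N\|_{L^{q_0}}\lesssim N^C.
\end{equation}
Fix $q\in(1,q_0)$. We show that
\begin{equation}\label{martingale}
\big|\EE[f_{2N}\mid\cF_N]-f_N\big|\leq CN^{-1/4}f_N+r_N,\qquad\|r_N\|_{L^q}=O(N^{-\infty}).
\end{equation}
It suffices to consider large $N$.

Let $v=\Pi_{2N}u$ and $W=\beta\int(u_{2N}^3-u_N^3)$. Since $\int u_N=\int v=0$, the terms
\[
W_1=3\beta\int u_N^2v,\qquad W_2=3\beta\int u_Nv^2,\qquad W_3=\beta\int v^3
\]
belong, conditionally on $\cF_N$, to the first, second and third chaos. We prove that $W$ is conditionally almost Gaussian by the Malliavin--Stein method \cite{NP}. Let $\nabla$ be the gradient in the normalized Gaussian coordinates of $v$. Gaussian integration by parts gives
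\begin{equation}\label{stein}
\EE[Wg(W)\mid\cF_N]=\EE[\Theta g'(W)\mid\cF_N],\qquad\Theta=\sum_{i,j}j^{-1}\nabla W_i\cdot\nabla W_j.
\end{equation}
The polynomial $\Theta$ is a fixed linear combination of the terms
\[
\la c(D)\Pi_{2N}(a_1a_2),a_3a_4\ra,\qquad a_i\in\{u_N,v\},
\]
and $c(D)\Pi_{2N}$ has norm at most $N^{-2}$ on $L^2$. So $s_N^2:=\EE\Theta=\EE W^2$ is bounded. The gradient of $\Theta$ in all the Gaussian coordinates has length at most $CN^{-2}(\|u_N\|_{L^\infty}+\|v\|_{L^\infty})^3$. The Poincar\'e inequality, \eqref{supnorm} and \eqref{hyper} give
\begin{equation}\label{theta}
\|\Theta-s_N^2\|_{L^p}\leq Cp^2N^{-1/3},\qquad p\geq2.
\end{equation}
Take $g(x)=x^{p-1}$ in \eqref{stein}, with $p\leq N^{1/6}$ even. This gives $\|W\|_{L^p}^2\leq p\|\Theta\|_{L^{p/2}}\leq Cp$. The choice $p\approx(\log N)^{3/2}$ shows that the event $\{|W|>\frac1{100}\log N\}$ is negligible.

Let $\chi:\R\to[0,1]$ be smooth, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\mathfrak h(x)=e^x\chi(100x/\log N)$, so that $|\mathfrak h|+|\mathfrak h''|\lesssim N^{1/50}$. Since $\|M_{2N}^4-M_N^4\|_{L^p}\lesssim_pN^{-1/2}$,
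\begin{equation}\label{ratio}
F_{2N}=F_N\big(\mathfrak h(W)+O(N^{-1/4})\big)\quad\text{outside a negligible event}.
\end{equation}
Let $\mathfrak g$ be an independent standard Gaussian, and let $z_N=\EE\mathfrak h(s_N\mathfrak g)\approx1$. Differentiate $\EE[\mathfrak h(\sqrt t\,W+\sqrt{1-t}\,s_N\mathfrak g)\mid\cF_N]$ in $t$ and use \eqref{stein}. This gives
\[
\big|\EE[\mathfrak h(W)\mid\cF_N]-z_N\big|\leq\tfrac12\|\mathfrak h''\|_{L^\infty}\,\EE\big[|\Theta-s_N^2|\bigm|\cF_N\big].
\]
By \eqref{theta}, the right side is at most $N^{-1/4}$ outside a negligible event. By \eqref{crude} and H\"older's inequality, the restrictions of $F_N$ and $F_{2N}$ to negligible events are $O(N^{-\infty})$ in $L^q$. Together with \eqref{ratio} this yields
\[
\big|\EE[F_{2N}\mid\cF_N]-z_NF_N\big|\leq CN^{-1/4}F_N+r_N',\qquad\|r'_N\|_{L^q}=O(N^{-\infty}).
\]
Taking expectations gives $\cZ_{2N}=z_N\cZ_N(1+O(N^{-1/4}))$, and \eqref{martingale} follows.

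Finally, fix $N$ and let $g_j=\EE[f_{2^jN}\mid\cF_N]$. This is the density of $u_N$ under $\rho_{2^jN}$, and $g_0=f_N$. By \eqref{martingale},
\[
|g_{j+1}-g_j|\leq C(2^jN)^{-1/4}g_j+\EE[r_{2^jN}\mid\cF_N].
\]
Let $r=\sum_j\EE[r_{2^jN}\mid\cF_N]$, which is $O(N^{-\infty})$ in $L^q$. Iteration gives first $g_j\lesssim f_N+r$, and then
\[
\sum_j|g_{j+1}-g_j|\lesssim N^{-1/4}f_N+r.
\]
So $g_j$ converges in $L^q$, and \eqref{density} holds for every $g_j$ and for the limit. The limits for different $N$ are consistent probability densities. Kolmogorov's extension theorem defines $\rho$.
\end{proof}

\end{document}
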